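\documentclass[final,3p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\G}{\mathcal G}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ov}{\overline}
\newtheorem{Def}{Definition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{co}{Corollary}[section]
\newtheorem{exem}{Example}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\begin{document}
\begin{frontmatter}
\title{On the structure of compact Hessian manifolds and their generalized Hessian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of compact Hessian manifolds in every dimension. The universal cover of such a manifold is $\R^k\times\Om$, where $\Om$ is a convex domain containing no line. We prove that there is an affine map $h$ from $\Om$ to the positive definite matrices such that the fundamental group preserves the Hessian of $\frac12\langle h_y^{-1}x,x\rangle$. The tensor $h$ is one of the generalized pseudo-Hessian structures that Benayadi and Boucetta attach to commutative associative algebras. We also prove that a convex domain with no line and with a cocompact automorphism group is a product of a homogeneous domain and divisible cones. It follows that a finite cover of any compact Hessian manifold is diffeomorphic to a product of a locally homogeneous Hessian manifold and closed convex projective manifolds. The map $h$ need not be constant. This gives compact Hessian manifolds which are not built from flat and hyperbolic ones, and we show that they first appear in dimension four.
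\end{abstract}

\begin{keyword}
Hessian manifolds \sep generalized pseudo-Hessian structures \sep convex cones \sep Riemannian foliations \sep commutative associative algebras
\MSC 53C15 \sep \MSC 53A15 \sep \MSC 53C12 \sep \MSC 22E40
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{s1}

Recall that a Hessian manifold is a manifold $M$ with a flat torsion-free connection $\na$ and a Riemannian metric which is locally of the form $\na d\phi$. These manifolds are the real counterparts of K\"ahler manifolds, and they are the dually flat spaces of information geometry (see \cite{shima}). The basic global problem of the theory is to describe the compact ones. There are two classical families: the flat Riemannian manifolds, and the compact quotients of convex cones containing no line, which are called hyperbolic.

Shima \cite{shima81} proved that the universal cover of a compact Hessian manifold is a convex domain. It is therefore a product $\R^k\times\Om$, where $\Om$ contains no line. When $k=0$, the work of Koszul \cite{koszul} and Vey \cite{vey} shows that $\Om$ is a cone. When there is a parallel volume form, Cheng and Yau \cite{cy} showed that $\na$ is the connection of a flat metric. Homogeneous Hessian manifolds were described in \cite{shima80}. For general compact Hessian manifolds, the results we know of are topological restrictions, results on products, and a classification in dimension three \cite{gnandi,gp,liu,osipov}.

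In \cite{bb}, Benayadi and Boucetta introduced generalized pseudo-Hessian structures. These are symmetric bivector fields, possibly degenerate, which are to Hessian metrics what Poisson tensors are to symplectic forms. They showed that the dual of a commutative associative algebra $\mathcal A$ carries such a structure, whose leaves are the orbits of a linear action of $(\mathcal A,+)$. They noticed that this action is isometric on the leaves when $\mathcal A^3=0$.

In this paper, we show that the structures with $\mathcal A^3=0$ govern all compact Hessian manifolds. Let us describe the results. Let $y\mapsto h_y$ be an affine map from $\Om$ to the positive definite symmetric $k\times k$ matrices, and let $H(\Om,h)$ be the group of affine transformations
\[ (x,y)\longmapsto\big(A(x+h_y\xi),\sigma y\big),\qquad \xi\in\R^k,\ A\in\GL_k(\R),\ \sigma\in\Aut(\Om),\ h_{\sigma y}=Ah_yA^*, \]
of $\R^k\times\Om$. This group preserves an explicit Hessian metric. Our main result, Theorem \ref{main}, states that \emph{a compact affine manifold admits a Hessian metric if and only if it is the quotient of some $\R^k\times\Om$ by a discrete subgroup of some $H(\Om,h)$.}

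The next step is to determine $\Om$. Theorem \ref{cones} states that an indecomposable cone with a cocompact automorphism group is either homogeneous or has a discrete projective automorphism group. This was proved by Benoist \cite{benoist} for cones divided by a discrete group. For general cocompact groups, partial results and low dimensional lists are in \cite{vey,jo}. We deduce Theorem \ref{dec}: \emph{every compact Hessian manifold has a finite cover diffeomorphic to $M_0\times N_1\times\dots\times N_r$, where $M_0$ is a locally homogeneous Hessian manifold and the $N_i$ are closed convex projective manifolds.}

The analogy with K\"ahler geometry might suggest that $h$ is always constant and that $\Om$ is always a cone. This is false. We exhibit a compact Hessian $4$-manifold which is the mapping torus of a hyperbolic automorphism of a Heisenberg nilmanifold. We show that such solvmanifolds are, up to finite covers, the only exceptions in dimension at most four.

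The paper is organized as follows. Section \ref{s2} collects the known results that we use and introduces the models. In Section \ref{s3}, we prove a growth estimate for Hessian metrics on a whole affine space. Section \ref{s4} contains the proof of the main theorem. Section \ref{s5} is devoted to convex cones, and Section \ref{s6} to the decomposition theorem. In Section \ref{s7}, we give examples and we treat dimension four.

{\bf Notations:} Manifolds are connected and without boundary. A convex domain is a nonempty open convex set. It is \emph{sharp} if it contains no line, and $\Aut(\Om)$ is the group of affine automorphisms of $\Om$. A \emph{cone} is a sharp convex domain stable under positive scalars, and $C^*$ is the open dual cone of $C$. An action is \emph{cocompact} if some compact set meets every orbit. The identity component of a Lie group $G$ is $G^\circ$.

\section{Convex domains, proper actions and model Hessian domains}\label{s2}

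This section recalls the classical material that we need and defines the model spaces.

\paragraph{Cones and sharp domains} The following facts are in \cite{vinberg}. The characteristic function of a cone $C$ is $\chi_C(x)=\int_{C^*}e^{-\langle\xi,x\rangle}d\xi$. The map $x\mapsto x^*=-d_x\log\chi_C$ is an $\Aut(C)$-equivariant diffeomorphism from $C$ onto $C^*$. For a sharp domain $\Om$, let $\chi_\Om$ be the restriction to $\Om\times\{1\}$ of the characteristic function of the cone over $\Om\times\{1\}$. Then $\Aut(\Om)$ preserves the volume $\chi_\Om\,dy$ and the Riemannian metric $\na d\log\chi_\Om$, and it acts properly. Homogeneous cones and their duals are semialgebraic. Finally, every cone is uniquely a product of indecomposable cones, which its automorphisms permute.

\begin{Def}
A cone $C\subset V$, with $\dim V\geq2$, is of \emph{discrete type} if $\Aut(C)/\R_+$ is discrete, acts cocompactly on $C/\R_+$, and has a Zariski closure containing $\mathrm{PSL}(V)$.
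\end{Def}

\paragraph{Four theorems} We use the following results.
\begin{enumerate}
\item[(S)] The developing map of a compact Hessian manifold is a diffeomorphism from the universal cover onto a convex domain (Shima \cite{shima81}).
\item[(JCP)] A smooth convex function on $\R^k$ whose Hessian has constant positive determinant is a quadratic polynomial (J\"orgens, Calabi and Pogorelov, see \cite{pog}).
\item[(BG)] If the structural Lie algebra of a Riemannian foliation of a compact manifold is not nilpotent, then the generic leaves have exponential growth (Breuillard and Gelander \cite{bg}, answering a question of Carri\`ere \cite{carriere}).
\item[(B)] Let $C$ be an indecomposable cone such that a discrete subgroup of $\Aut(C)/\R_+$ acts cocompactly on $C/\R_+$. Then $C$ is homogeneous or of discrete type (Benoist \cite{benoist}).
\end{enumerate}

\paragraph{Two lemmas on group actions}
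\begin{Le}\label{trans}
A Lie group with finitely many components which acts smoothly, properly and cocompactly on a contractible manifold acts transitively.
\end{Le}
\begin{proof}
By \cite{abels}, the manifold is $G\times_KS$, where $K$ is a maximal compact subgroup of the group $G$ and $S$ is a manifold. Here $S$ is compact, contractible and without boundary, so it is a point.
\end{proof}

\begin{Le}\label{dense}
Let $C\subset V$ be of discrete type and let $\G\subset\Aut(C)$ act cocompactly on $C$.
\begin{enumerate}
\item[$(i)$] A homogeneous polynomial on $V^*$ which $\G$ preserves up to scalars is constant.
\item[$(ii)$] A semialgebraic subset of $\ov{C^*}$ which is stable under $\G$ and under positive scalars is contained in $\{0\}$.
\end{enumerate}
\end{Le}
\begin{proof}
The image of $\G$ in $\Aut(C)/\R_+$ has finite index. So the Zariski closure of $\R_+\G$ contains $\mathrm{SL}(V)$, which is transitive on $V^*\setminus\{0\}$. This gives $(i)$. The stabilizer of a semialgebraic set is a semialgebraic group, so it has finite index in its Zariski closure. In $(ii)$ it therefore contains $\mathrm{SL}(V)$.
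\end{proof}

\paragraph{The models} Let $L$ be a vector space and $\Om$ a sharp domain. Let $y\mapsto h_y$ be an affine map on $\Om$ whose values are positive definite symmetric maps $L^*\to L$. We call $(\Om,h)$ a \emph{model}. We define $H(\Om,h)$ as in the introduction, with $\xi\in L^*$ and $A\in\GL(L)$, and we put
\[ \phi_h(x,y)=\tfrac12\langle h_y^{-1}x,x\rangle,\qquad \tau_\xi(x,y)=(x+h_y\xi,y). \]

\begin{pr}\label{model}
The form $\na d(\phi_h+\log\chi_\Om)$ is an $H(\Om,h)$-invariant Hessian metric on $L\times\Om$. In particular, $H(\Om,h)$ acts properly.
\end{pr}
\begin{proof}
We have $\phi_h(x,y)=\sup_p\big(\langle p,x\rangle-\frac12\langle p,h_yp\rangle\big)$, a supremum of affine functions. So $\phi_h$ is convex. Its Hessian is positive definite on $L$, and that of $\log\chi_\Om$ has kernel $L$. Hence the sum is positive definite. The maps $(x,y)\mapsto(Ax,\sigma y)$ preserve $\phi_h$, and
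\[ \phi_h\circ\tau_\xi-\phi_h=\langle\xi,x\rangle+\tfrac12\langle\xi,h_y\xi\rangle \]
is affine. Thus $H(\Om,h)$ is a closed group of isometries.
\end{proof}

\begin{remark}\label{algebra}
Let $\mathcal F$ be the space of affine functions on $\Om$ and put $\mathcal A=L^*\oplus\mathcal F$. Define $\xi.\eta=\langle\xi,h\eta\rangle\in\mathcal F$ for $\xi,\eta\in L^*$, and let all other products vanish. This algebra is commutative and $\mathcal A^3=0$. Evaluation embeds $L\times\Om$ in an affine hyperplane of $\mathcal A^*$. There the linear generalized pseudo-Hessian structure of \cite{bb} is the bivector field $h$, and the action of $\xi\in\mathcal A$ considered in \cite{bb} is $\tau_\xi$. The tensor $h$ is $H(\Om,h)$-invariant, so it descends to every quotient.
\end{remark}

\section{Hessian metrics on a whole affine space}\label{s3}

The two lemmas of this section will be applied both to compact Hessian manifolds and to cones. For a function $f$ with positive definite Hessian, we write $|v|_x$ for the norm defined by the Hessian at $x$, and we put
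\[ B(x,x')=f(x')-f(x)-d_xf(x'-x)\geq0. \]

\begin{Le}\label{growth}
Let $f$ be a smooth function on $\R^k$ with positive definite Hessian. Suppose that, for every $\epsilon>0$,
\[ c_\epsilon:=\sup\{B(x,x+v):\ x\in\R^k,\ |v|_x\leq1/\epsilon\}<\infty . \]
Let $T_R$ be the Riemannian ball of radius $R$ centered at $0$. Then, for every $\epsilon>0$, the sets $T_R$ and $df(T_R)$ lie in Euclidean balls of radius $O(e^{\epsilon R})$. The Riemannian volume of $T_R$ is $O(e^{k\epsilon R})$.
\end{Le}
\begin{proof}
For $|v|_{x'}=1/\epsilon$, we have
\[ 0\leq B(x,x'+v)=B(x,x')+(d_{x'}f-d_xf)(v)+B(x',x'+v). \]
Hence the differential of $x'\mapsto B(x,x')$ has Riemannian norm at most $\epsilon(B(x,x')+c_\epsilon)$. Integrating along paths gives $B(x,x')\leq c_\epsilon e^{\epsilon\,\mathrm{dist}(x,x')}$.

We may assume that $f(0)=0$ and $d_0f=0$. By convexity, $B(0,x)=f(x)\geq a\|x\|-b$ for some constants $a,b>0$. Moreover,
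\[ B(x,0)=\sup_w\big(d_xf(w)-f(w)\big)\geq\|d_xf\|-\max_{\|w\|\leq1}f(w). \]
This proves the first assertion. The map $df$ is injective, so the Cauchy--Schwarz inequality gives
\[ \int_{T_R}(\det\na df)^{1/2}dx\leq|T_R|^{1/2}\,|df(T_R)|^{1/2}, \]
where $|\cdot|$ is the Lebesgue measure. The second assertion follows.
\end{proof}

\begin{Le}\label{quad}
Let $f$ be a convex function on $\R^k$ whose graph contains no line. Suppose that a Lie group of affine maps of the form $(x,t)\mapsto(nx,t+a_n(x))$ acts transitively on this graph. Then $f$ is a quadratic polynomial with positive definite Hessian.
\end{Le}
\begin{proof}
Local sections of the orbit map $n\mapsto n0$ show that $f$ is smooth. Since the graph contains no line, $df(\R^k)$ has nonempty interior. By Sard's theorem the Hessian is nondegenerate at some point, and by homogeneity it is nondegenerate everywhere. The group preserves $B$, so Lemma \ref{growth} applies.

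Let $n$ be an element of the group, with linear part $A$. The Riemannian unit ball at $n^j0$ has Lebesgue measure $|\det A|^j|T_1|$, and it lies in $T_R$ with $R=O(j)$. Lemma \ref{growth} gives $|\det A|\leq1$. The same holds for $n^{-1}$, so $|\det A|=1$. Thus $\det\na df$ is constant, and (JCP) applies.
\end{proof}

\section{Compact Hessian manifolds as quotients of the models}\label{s4}

By Proposition \ref{model}, every manifold quotient of a model is Hessian. We now consider the converse.

\begin{problem}
Which compact affine manifolds admit a Hessian metric?
\end{problem}

\begin{theo}\label{main}
A compact affine manifold $(M,\na)$ admits a Hessian metric if and only if it is affinely isomorphic to $\Ga\backslash(L\times\Om)$, where $(\Om,h)$ is a model and $\Ga$ is a discrete subgroup of $H(\Om,h)$ acting freely and cocompactly. Given a Hessian metric $g$ on $M$, the model can be chosen so that the lift of $g$ has a potential $\phi$ with $\phi-\phi_h$ bounded on each $L\times\{y\}$.
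\end{theo}

Let us fix the notation for the proof. By (S), $M=\Ga\backslash D$, where $D$ is a convex domain in a vector space $V$ and $\Ga$ is a discrete group of affine maps. Let $L$ be the space of directions of the lines contained in $D$. Let $\Om$ be the image of $D$ under $q:V\to V/L$. It is sharp, and $D=q^{-1}(\Om)$. We call the fibers of $q:D\to\Om$ the \emph{leaves}. The group $\Ga$ acts on $\Om$ through a homomorphism $\rho$. We put
\[ G=\ov{\rho(\Ga)}\subset\Aut(\Om),\qquad \Ga_0=\rho^{-1}(G^\circ). \]
Let $\phi$ be a potential of $g$ on $D$. For $\gamma\in\Ga$ the function $a_\gamma=\phi\circ\gamma-\phi$ is affine. We regard $\Ga$ as a discrete group of affine maps of $V\times\R$, acting by $\gamma(z,t)=(\gamma z,t+a_\gamma(z))$. It preserves the graph of $\phi$.

The proof rests on the next two lemmas.

\begin{Le}\label{solv}
The group $\Ga_0$ is virtually solvable.
\end{Le}
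\begin{proof}
The function $(z,v)\mapsto B(z,z+v)$ is defined on all of $D\times L$ and is $\Ga$-invariant. Since $M$ is compact, it is bounded on each set $\{|v|_z\leq1/\epsilon\}$. By Lemma \ref{growth}, every leaf has subexponential volume growth.

The leaves project to a foliation of $M$, whose leaves also have subexponential growth. This foliation is Riemannian, with transverse metric $\na d\log\chi_\Om$. Its holonomy pseudogroup is generated by $\rho(\Ga)$, so its structural Lie algebra is the Lie algebra of $G$ (see \cite{molino}). By (BG), $G^\circ$ is nilpotent.

The kernel of $\rho$ acts freely, properly and isometrically on a leaf, so it contains no nonabelian free group. Since $\Ga_0/\ker\rho$ is nilpotent, the same is true of $\Ga_0$. The Tits alternative \cite{tits} concludes the proof.
\end{proof}

The following construction is a relative version of the syndetic hull of Fried and Goldman \cite{fg}.

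\begin{Le}\label{hull}
There are a subgroup $\Ga_1\subset\Ga_0$ of finite index and a closed connected group $N$ of affine maps $(z,t)\mapsto(nz,t+a_n(z))$ with the following properties.
\begin{enumerate}
\item[$(i)$] $\Ga_1$ is a cocompact lattice in $N$, and $N$ preserves $D$.
\item[$(ii)$] Each leaf is contained in $\Ga_1K$ for some compact set $K\subset D$.
\item[$(iii)$] The subgroup $N_1\subset N$ which acts trivially on $\Om$ is transitive on each leaf.
\end{enumerate}
\end{Le}
\begin{proof}
Choose a solvable subgroup $\Ga_1\subset\Ga_0$ of finite index whose Zariski closure is Zariski connected. Let $Z$ be the group of real points of this closure. Its elements have the required form and preserve the direction $L$, so $\rho$ extends to an algebraic homomorphism on $Z$. The group $\rho(\Ga_1)$ is dense in $G^\circ$, so $G^\circ\subset\rho(Z)$.

Let $U$ be the Zariski closure of $[\Ga_1,\Ga_1]$. It is a connected unipotent normal subgroup of $Z$, and $Z/U$ is abelian. The discrete group $\Ga_1\cap U$ is Zariski dense in $U$, hence cocompact \cite[Chapter II]{rag}. So the image of $\Ga_1$ in $Z/U$ is discrete. The group $[G^\circ,G^\circ]$ is connected and unipotent, hence Zariski closed, and so it contains $\rho(U)$.

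The preimage of $G^\circ$ in $Z$ has finitely many components. Let $Y$ be its identity component, and replace $\Ga_1$ by $\Ga_1\cap Y$. Then $U\subset Y$, the map $\rho:Y\to G^\circ$ is onto, and its kernel $Y_1$ has finitely many components. Write $Y/U=\R^a\times\mathbb T^b$. Let $P\subset\R^a$ be the span of the projection of $\Ga_1$, and let $N$ be the preimage of $P\times\mathbb T^b$ in $Y$. Then $(i)$ holds. In particular, $N$ acts properly on $D$.

The quotient $Y/N$ is a vector group. The image of $Y_1$ in it is a linear subspace, because $Y_1$ has finitely many components. So $NY_1$ is closed, and $\rho(N)$ is closed in $G^\circ$. It is also dense, hence $\rho(N)=G^\circ$. It follows that $Y_1/N_1\cong Y/N$ is a vector group. Therefore $N_1$ has finitely many components.

Let $F$ be a leaf and let $K_0$ be a compact set with $\Ga K_0=D$. Since $G$ acts properly on $\Om$, the elements $\gamma$ such that $\gamma K_0$ meets $F$ have $\rho(\gamma)$ in a compact subset of $G$. They lie in finitely many cosets of $\Ga_0$, hence of $\Ga_1$. This gives $(ii)$. Likewise, the elements $\gamma\in\Ga_1$ such that $\gamma K$ meets $F$ have their images in a compact subset of $G^\circ=N/N_1$. So $N_1$ acts cocompactly on $F$, and Lemma \ref{trans} gives $(iii)$.
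\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\in N$, put $\phi^n(z)=\phi(nz)-a_n(z)$. The graph of $\phi^n$ is the image of the graph of $\phi$ under $n^{-1}$, so $\phi^{\gamma n}=\phi^n$ for $\gamma\in\Ga_1$. Using the invariant probability measure on $\Ga_1\backslash N$, define
\[ \bar\phi=\int_{\Ga_1\backslash N}\phi^n\,dn . \]
This function is smooth, its Hessian is positive definite, and its graph is $N$-invariant. The difference $\bar\phi-\phi$ is $\Ga_1$-invariant. By Lemma \ref{hull}$(ii)$, it is bounded on each leaf.

Choose coordinates $(x,y)$ on $D=L\times\Om$. By Lemmas \ref{hull}$(iii)$ and \ref{quad}, $\bar\phi$ is quadratic on each leaf. So
\[ \bar\phi(x,y)=\tfrac12\big\langle h_y^{-1}(x-m_y),x-m_y\big\rangle+c_y, \]
where $h$, $m$ and $c$ are smooth and $h_y$ is positive definite. For $p\in L^*$,
\begin{equation}\label{leg}
\min_x\big(\bar\phi(x,y)-\langle p,x\rangle\big)=-\tfrac12\langle p,h_yp\rangle-\langle p,m_y\rangle+c_y .
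\end{equation}
The Hessian of the left-hand side with respect to $y$ is the inner product that $\na d\bar\phi$ induces on $V/L$ at the minimum point. The group $N_1$ preserves $\na d\bar\phi$, acts trivially on $V/L$ and is transitive on the leaf. So this Hessian does not depend on $p$. By \eqref{leg}, $h$ and $m$ are affine functions of $y$. After the affine change of coordinates $x\mapsto x-m_y$, we have $m=0$. Then $(\Om,h)$ is a model and $\phi-\phi_h$ is bounded on each leaf.

Now let $\gamma$ be any element of $\Ga$, and write $\gamma(x,y)=(Ax+b(y),\sigma y)$. On each leaf, $\phi_h\circ\gamma-\phi_h-a_\gamma$ is a bounded polynomial, so it is constant. Let $\xi\in L^*$ be the restriction to $L$ of the linear part of $a_\gamma$. Comparing the terms of degree two and one in $x$, we get
\[ A^*h_{\sigma y}^{-1}A=h_y^{-1},\qquad A^*h_{\sigma y}^{-1}b(y)=\xi . \]
Thus $h_{\sigma y}=Ah_yA^*$ and $b(y)=Ah_y\xi$, which means that $\gamma\in H(\Om,h)$. The converse is Proposition \ref{model}.
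\end{proof}

\begin{co}
Let $M$ be a compact Hessian manifold. Then $M$ carries a positive semidefinite generalized pseudo-Hessian structure which is locally the one of an algebra with $\mathcal A^3=0$. The leaves of this structure are the images of the maximal affine subspaces of the universal cover. If $\na$ is complete, then $\na$ is the Levi-Civita connection of a flat Riemannian metric.
\end{co}
\begin{proof}
The first two assertions follow from Remark \ref{algebra}. If $\na$ is complete, then $\Om$ is a point and $H(\Om,h)$ is a Euclidean group.
\end{proof}

\section{Cones with a cocompact automorphism group}\label{s5}

In Theorem \ref{main}, $\Ga$ acts cocompactly on $\Om$, but its image in $\Aut(\Om)$ need not be discrete. So (B) does not apply directly. The aim of this section is to remove its discreteness hypothesis.

\begin{theo}\label{cones}
Let $C\subset V$ be an indecomposable cone on which $\Aut(C)$ acts cocompactly. Then $C$ is homogeneous or of discrete type.
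\end{theo}

Let $\G$ be the intersection of $\Aut(C)$ with the Zariski identity component of its Zariski closure. It is closed and has finite index in $\Aut(C)$, so it acts cocompactly on $C$ and on $C^*$. We write $x\leq x'$ if $x'-x\in\ov C$. We fix a minimal nonzero $\G$-invariant subspace $W\subset V$. The first two lemmas below are close to results of Vey \cite{vey}, and we prove them in the form we need.

\begin{Le}\label{rank}
The closure of $\G$ in $\mathrm{End}(V)$ contains an operator of rank one. The space $W$ is spanned by $W\cap\ov C$. If $W$ meets $C$, then $W=V$.
\end{Le}
\begin{proof}
Let $e$ span an extreme ray of $\ov C$, and let $x\in C$. Write $e+x/n=g_nk_n$, with $g_n\in\G$ and $k_n$ in a compact subset of $C$. For $v\in\ov C$ there is a constant $c$ such that $0\leq g_nv\leq c(e+x/n)$ for all $n$. So a subsequence of $(g_n)$ converges to an operator $e\otimes\ell$, with $\ell\in\ov{C^*}\setminus\{0\}$. This operator preserves $W$. If $W$ meets $C$, then $\ell_{|W}\neq0$, so $e\in W$. This holds for all extreme rays, hence $W=V$.

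Apply the same argument to $C^*$, starting from an extreme vector $\ell$ of $\ov{C^*}$ with $\ell_{|W}\neq0$. We get a limit $e\otimes\ell$ with $e\in\ov C\setminus\{0\}$, and then $e\in W$. So $W\cap\ov C$ spans a nonzero invariant subspace, which must be $W$.
\end{proof}

Let $C_W$ be the interior of $W\cap\ov C$ in $W$. It is a cone.

\begin{Le}\label{fiber}
For every $x\in C$, the set $F=\ov C\cap(x+W)$ is a translate of $\ov{C_W}$.
\end{Le}
\begin{proof}
For $x'\in C$, put $S(x')=\{v\in W:-x'\leq v\leq x'\}$. For $e\in C_W$, put $I(e)=\{v\in W:-e\leq v\leq e\}$. There is a constant $\kappa$ such that every $x'\in C$ admits an $e\in C_W$ with
\[ I(e)\subset S(x')\subset\kappa I(e). \]
Indeed, this is clear for $x'$ in a compact set, and the property is $\G$-invariant.

The recession cone of $F$ is $\ov{C_W}$. So each $\ell\in C_W^*$, viewed as an affine function on $F$, attains its minimum at some point $x_\ell$. Fix $w\in C_W$, and take $x'=x_\ell+sw$ with $s>0$. The corresponding $e$ satisfies $x'-e\in F$, so $\ell(e)\leq s\ell(w)$. Hence $S(x')$ has diameter $O(s)$. If the tangent cone of $F$ at $x_\ell$ contained a line $\R v$, then for every $R$ we would have $sRv\in S(x')$ for small $s$. This is impossible, so the tangent cone is sharp.

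Consequently the minimum point is unique, since otherwise we could take a midpoint. So $x_\ell$ depends continuously on $\ell$. Moreover, the normal cone of $F$ at $x_\ell$ has nonempty interior, and a convex set has only countably many points with this property. As $C_W^*$ is connected, $x_\ell$ does not depend on $\ell$. Therefore $F=x_\ell+\ov{C_W}$.
\end{proof}

Suppose now that $W\neq V$. Let $E$ be the space of directions of the lines contained in the image of $C$ in $V/W$. Let $C'$ be the image of $C$ in $V'=(V/W)/E$. It is a cone, and $V'\neq0$ by Lemma \ref{rank}. Choose a linear identification $V=W\oplus E\oplus V'$. By Lemma \ref{fiber},
\begin{equation}\label{siegel}
C=\{(w,u,z):\ z\in C',\ w-\Phi(u,z)\in C_W\}
\end{equation}
for some map $\Phi:E\times C'\to W$. For $\ell\in\ov{C_W^*}$, the function $\ell\circ\Phi$ is convex. For $x=(w,u,z)$, put $\delta(x)=w-\Phi(u,z)$. This is the greatest element of $W$ which is $\leq x$. So $\delta:C\to C_W$ is equivariant, order preserving and homogeneous of degree one. In particular, $\G$ acts cocompactly on $C_W$, as it does on $C'$.

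\begin{Le}\label{rational}
\begin{enumerate}
\item[$(i)$] For $\ell\in C_W^*$ and $z\in C'$, the function $u\mapsto\ell(\Phi(u,z))$ is a quadratic polynomial with positive definite Hessian $Q(\ell,z)$.
\item[$(ii)$] For $\lambda\in V^*$ with $\lambda_{|W}\in C_W^*$, the function $f_\lambda(z)=\inf\{\lambda(w,u,z):(w,u,z)\in C\}$ is linear in $z$.
\item[$(iii)$] The matrix $Q(\ell,z)^{-1}$ is linear in $z$. The maps $\Phi$ and $\lambda\mapsto f_\lambda$ are rational.
\end{enumerate}
\end{Le}
\begin{proof}
$(i)$ Give $C$ the Thompson metric $d(x,x')=\inf\{\log c:\ x\leq cx',\ x'\leq cx\}$. For $t\geq0$, the map $\theta_t(x)=x+t\delta(x)$ is an equivariant bijection of $C$. It is order preserving and homogeneous, so it does not increase $d$. It induces a surjective nonexpanding map of the compact metric space $C/\G$. Such a map is an isometry.

Let $x,x'\in C$ have the same $\delta$ and the same $z$, and put $v=x-x'=\theta_tx-\theta_tx'$. The image of $v$ in $V/W$ lies in $E$. So, for every $\epsilon>0$, \eqref{siegel} shows that $\epsilon\theta_tx\pm v\in C$ for large $t$. Hence $d(\theta_tx,\theta_tx')\to0$. Since $\theta_t$ is an isometry of $C/\G$, the points $x$ and $x'$ lie in the same orbit.

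Write $\ell=e^*$ with $e\in C_W$. The stabilizer of $(e,z)$ in $\G$ fixes $\ell$, and we have just shown that it is transitive on $\{(e+\Phi(u,z),u,z):u\in E\}$. So it acts transitively on the graph of $u\mapsto\ell(e+\Phi(u,z))$, by maps of the form required in Lemma \ref{quad}. Suppose that this function were affine on a line. As $\ell$ is interior to $\ov{C_W^*}$, all the convex functions $\ell'\circ\Phi$ with $\ell'\in\ov{C_W^*}$ would be affine on that line. Then $C$ would contain a line, which is false. So Lemma \ref{quad} gives $(i)$.

$(ii)$ The function $f_\lambda$ is convex and homogeneous, and it is finite by $(i)$. By cocompactness, there is an $\epsilon>0$ with the following property. If $x\in C$ lies over $z$ and $z\pm v\in\ov{C'}$, then $v$ has a lift $\tilde v\in V$ with $x\pm\epsilon\tilde v\in C$. It follows that $f_\lambda(z+\epsilon v)+f_\lambda(z-\epsilon v)\leq2\lambda(x)$. Taking the infimum over $x$, we can replace the right-hand side by $2f_\lambda(z)$. So the convex function $f_\lambda$ is affine, and hence linear.

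$(iii)$ Write $\ell(\Phi(u,z))=\frac12\langle Q(u-m),u-m\rangle+c$. For $\lambda=(\ell,-p,0)$, we get
\[ f_\lambda=-\tfrac12\langle p,Q^{-1}p\rangle-\langle p,m\rangle+c. \]
By $(ii)$, $Q^{-1}$, $m$ and $c$ are linear in $z$. Letting $\ell$ run through a basis of $W^*$ shows that $\Phi$ is rational. Finally, $f_\lambda(z)$ is the minimum of a quadratic polynomial which depends linearly on $\lambda$, so it is rational in $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
We argue by induction on $\dim V$. The case $\dim V=1$ is trivial.

Suppose first that $W=V$. Then $\G$ acts irreducibly, and its commutant is $\R$ because its closure contains an operator of rank one. So the Zariski closure of $\G/\R_+$ is semisimple. The Lie algebra of $\G/\R_+$ is an ideal in the Lie algebra of this closure. Hence, up to finite index and finite kernel, $\G/\R_+$ is the product of a connected semisimple group and a discrete group. The first factor has a cocompact lattice \cite{borel}, so (B) applies.

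Suppose now that $W\neq V$. We will show that $C$ is homogeneous. By Zariski connectedness, $\G$ preserves each indecomposable factor of $C_W$ and of $C'$. In particular, $C_W$ is indecomposable. By induction, $C_W$ and the factors of $C'$ are homogeneous or of discrete type.

\emph{The cone $C_W$ is homogeneous.} The rational function $\det Q(\ell,z)$ is polynomial in $\ell$, and its reciprocal is polynomial in $z$. So it equals $a(\ell)/b(z)$, where $a$ and $b$ are polynomials and $a$ is homogeneous of degree $\dim E$. The group $\G$ preserves $a$ up to scalars. If $C_W$ were of discrete type, Lemma \ref{dense}$(i)$ would give $E=0$. Then $\Phi$ would be linear by Lemma \ref{rational}$(ii)$. By \eqref{siegel}, $C$ would be isomorphic to $C_W\times C'$, a contradiction.

\emph{The factors of $C'$ are homogeneous.} Suppose that $C_1\subset V_1$ is a factor of discrete type. Put $\mathcal U=\{\lambda\in V^*:\lambda_{|W}\in C_W^*\}$, and let $f^1_\lambda\in V_1^*$ be the restriction of $f_\lambda$ to $V_1$. The set
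\[ \{f^1_{\lambda+\mu}-f^1_\lambda-f^1_\mu:\ \lambda,\mu\in\mathcal U\} \]
lies in $\ov{C_1^*}$, and it is stable under $\G$ and under positive scalars. It is semialgebraic, because $C_W$ is homogeneous. By Lemma \ref{dense}$(ii)$, it is $\{0\}$. So $\lambda\mapsto f^1_\lambda$ extends to a linear map $P:V^*\to V_1^*$. We have $f_{\lambda+\eta}=f_\lambda+\eta$ for $\eta\in V'^*\subset V^*$, so $P$ is a projection onto $V_1^*$. Now
\[ C^*=\{\lambda\in\mathcal U:\ f_\lambda\in C'^*\}. \]
Write $\lambda=\lambda_0+\eta$ with $\lambda_0\in\ker P$ and $\eta\in V_1^*$. The conditions defining $C^*$ separate into $\eta\in C_1^*$ and conditions on $\lambda_0$ alone. So $C^*$ is decomposable, and hence so is $C$, a contradiction.

Thus $C_W$ and $C'$ are semialgebraic. By \eqref{siegel} and Lemma \ref{rational}$(iii)$, so is $C$. Then $\Aut(C)$ has finitely many components, and it is transitive by Lemma \ref{trans}.
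\end{proof}

\section{The decomposition of compact Hessian manifolds}\label{s6}

We now combine Theorems \ref{main} and \ref{cones}.

\begin{theo}\label{dec}
Let $M=\Ga\backslash(L\times\Om)$ be a compact Hessian manifold, with $\Ga\subset H(\Om,h)$.
\begin{enumerate}
\item[$(i)$] We have $\Om=\Om_0\times C_1\times\dots\times C_r$, where the $C_i$ are cones of discrete type. The map $h$ depends only on the variable in $\Om_0$, and $H(\Om_0,h)$ is transitive on $L\times\Om_0$.
\item[$(ii)$] A subgroup of finite index of $\Ga$ is a cocompact lattice in $H(\Om_0,h)\times\Aut(C_1)\times\dots\times\Aut(C_r)$.
\item[$(iii)$] A finite cover of $M$ is diffeomorphic to $M_0\times N_1\times\dots\times N_r$. Here $M_0$ is a compact quotient of the homogeneous Hessian domain $L\times\Om_0\times\R_+^r$, and $N_i$ is a closed manifold which is a quotient of the convex projective domain $C_i/\R_+$.
\end{enumerate}
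\end{theo}
\begin{proof}
Let $C$ be the cone over $\Om\times\{1\}$ and let $t$ be the last coordinate. The group $\R_+\times\Ga$ acts cocompactly on $C$. By Theorem \ref{cones}, $C=C_0\times C_1\times\dots\times C_r$, where $C_0$ is homogeneous and the other factors $C_i\subset V_i$ are of discrete type. We pass to a subgroup of finite index of $\Ga$ which preserves the factors. The ray of $t$ is invariant, so $t$ vanishes on each $V_i$, $i\geq1$, by Lemma \ref{dense}$(ii)$. Hence $\Om=\Om_0\times C_1\times\dots\times C_r$, where $\Om_0=C_0\cap\{t=1\}$ is semialgebraic.

Let $h^i$ be the linear part of $h$ on $V_i$. It is positive semidefinite at the points of $C_i$. The linear forms $y_i\mapsto\langle\xi,h^i_{y_i}\xi\rangle$, for $\xi\in L^*$, make up a semialgebraic subset of $\ov{C_i^*}$ which is stable under $\Ga$ and under positive scalars. So $h^i=0$ by Lemma \ref{dense}$(ii)$. This gives $(ii)$, since the product group acts properly. The group $H(\Om_0,h)$ is semialgebraic, and it acts properly and cocompactly on $L\times\Om_0$. By Lemma \ref{trans} it is transitive, which completes the proof of $(i)$.

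For $(iii)$, write $\Aut(C_i)=\R_+\times\Delta_i$, where $\Delta_i$ is the discrete group of elements of determinant $\pm1$. Write also $C_i=\R_+\times P_i$, where $P_i$ is a level set of $\chi_{C_i}$. Put $H'=H(\Om_0,h)\times\R_+^r$. This group is open in $H'\times\prod\Delta_i$, so $\Ga'=\Ga\cap H'$ is a cocompact lattice in $H'$. The image $\Delta$ of $\Ga$ in $\prod\Delta_i$ has finite index. Put $M_0=\Ga'\backslash(L\times\Om_0\times\R_+^r)$. Then
\[ M=\Delta\backslash(M_0\times P_1\times\dots\times P_r), \]
where $\Delta$ acts on $M_0$ by isometries.

The isometry group of $M_0$ is compact. Its identity component is a torus $T$, because $M_0$ is closed and aspherical \cite{cr}. The group $\Delta$ is finitely generated. After replacing it by a subgroup of finite index, we may assume that it maps to $T$, and then that this homomorphism factors through a free abelian group. By Selberg's lemma, we may also assume that $\Delta$ is a product of torsion-free subgroups $\Delta_i'\subset\Delta_i$. The corresponding finite cover of $M$ is a flat bundle with fiber $M_0$ over $\prod N_i$, where $N_i=\Delta_i'\backslash P_i$. Its holonomy $\Delta\to T$ can be deformed to the trivial homomorphism, so this bundle is smoothly trivial.
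\end{proof}

\begin{remark}
Theorem \ref{dec} reduces the study of compact Hessian manifolds to two established subjects: lattices in Lie groups and divisible convex sets. It does not enumerate either of them. The positivity of the metric is essential in Sections \ref{s3} and \ref{s4}, and we make no claim about indefinite metrics.
\end{remark}

\section{Examples and Hessian manifolds of dimension four}\label{s7}

In this last section, we show that nonconstant maps $h$ do occur, and we find the first dimension in which they do.

\begin{exem}\label{sol}
Take $L=\R^2$, $\Om=\{(u,y):y>u^2\}$ and $h=\begin{pmatrix}y&u\\u&1\end{pmatrix}$. The potential of Proposition \ref{model} is, up to a constant,
\[ \frac{(x_1-ux_2)^2}{2(y-u^2)}+\frac{x_2^2}{2}-\frac32\log(y-u^2). \]
The matrices $A(s,a)=\begin{pmatrix}s&a\\0&1\end{pmatrix}$, with $s>0$, act on $\Om$ by $h\mapsto AhA^*$. Together with the $\tau_\xi$, they generate a subgroup $\mathrm{Sol}\subset H(\Om,h)$ which is simply transitive on $\R^2\times\Om$. We have $A\tau_\xi A^{-1}=\tau_{(A^*)^{-1}\xi}$. So the $\tau_\xi$ and the $A(1,a)$ generate a Heisenberg group, on which $A(s,0)$ acts by
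\[ (a,\xi_1,\xi_2)\longmapsto(sa,s^{-1}\xi_1,\xi_2). \]
Choose $s$ with $s+s^{-1}=3$. Then $\mathrm{diag}(s,s^{-1})$ preserves a lattice $\Lambda\subset\R^2$, of some covolume $v$. In exponential coordinates, $\Lambda\times\frac v2\mathbb Z$ is a lattice in the Heisenberg group, and $A(s,0)$ normalizes it. Together they generate a cocompact lattice $\Ga\subset\mathrm{Sol}$. Thus $\Ga\backslash\mathrm{Sol}$ is a compact Hessian $4$-manifold.

The group $\Ga$ is solvable and not virtually abelian. The holonomy of a compact hyperbolic affine manifold is completely reducible \cite{vey}, so it is virtually abelian whenever it is virtually solvable. Hence no finite cover of $\Ga\backslash\mathrm{Sol}$ is homotopy equivalent to a product of a flat manifold and a hyperbolic affine manifold.
\end{exem}

\begin{exem}
In Example \ref{sol}, replace $y$ by a symmetric $2\times2$ matrix and $u$ by a vector of $\R^2$. Then $L=\R^3$ and $\Om=\{y>uu^*\}$. The group $H(\Om,h)$ contains the transitive subgroup $\mathrm{Heis}_5\rtimes\GL_2(\R)$, where $\GL_2(\R)$ acts on the quotient of $\mathrm{Heis}_5$ by its center as on $\R^2\oplus(\R^2)^*$.

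Consider the Hermitian form $a\bar a-3b\bar b$ over $\mathbb Q(\sqrt2)$. It is anisotropic, since $3$ is not a norm. The real points of its unitary group form $\GL_2(\R)$, acting on $\mathbb Q(\sqrt2)^2\otimes\R=\R^2\oplus(\R^2)^*$ and preserving a rational symplectic form. The integral points form a cocompact lattice \cite{mt}, which normalizes a lattice in $\mathrm{Heis}_5$. A torsion-free subgroup of finite index of the semidirect product gives a compact Hessian $8$-manifold. In its fundamental group, a surface group acts faithfully on a Heisenberg lattice.
\end{exem}

\begin{theo}\label{four}
Let $M=\Ga\backslash(L\times\Om)$ be a compact Hessian manifold, with $\Ga\subset H(\Om,h)$.
\begin{enumerate}
\item[$(i)$] If $\Om$ is a cone, then $h$ is constant and $\Ga\subset\mathrm{Isom}(L)\times\Aut(\Om)$.
\item[$(ii)$] If $\Om$ is not affinely isomorphic to a cone and $\dim M\leq4$, then $\dim M=4$. Moreover, $M$ is finitely covered by a quotient of the group $\mathrm{Sol}$, with the affine structure of Example \ref{sol}.
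\end{enumerate}
\end{theo}
\begin{proof}
In the coordinates $(p,y)$, with $p=h_y^{-1}x$, the group $H(\Om,h)$ acts by $(p,y)\mapsto((A^*)^{-1}(p+\xi),\sigma y)$. It preserves the volume $(\det h)^{1/2}\chi_\Om\,dp\,dy$. An $\Aut(\Om)$-invariant vector field $X$ on $\Om$ therefore defines a vector field $(0,X)$ on $M$. Its divergence is
\begin{equation}\label{div}
\mathrm{div}_{\chi_\Om dy}X+\tfrac12X(\log\det h),
\end{equation}
and this function has integral zero on $M$.

$(i)$ Let $X$ be the Euler field, for which the first term of \eqref{div} vanishes. The second term is $\frac12\mathrm{tr}(h_y^{-1}h'_y)$, where $h'$ is the linear part of $h$. Since $h'_y$ is positive semidefinite for $y\in\Om$, we get $h'=0$.

$(ii)$ By Vey's theorem \cite{vey}, $k=\dim L\geq1$, so $\dim\Om\leq3$. Cones of discrete type have dimension at least three, and $\Om$ is not a cone. So $r=0$ in Theorem \ref{dec}, and $H(\Om,h)$ is transitive. The homogeneous sharp domains of dimension at most three which are not cones are $\Pi_2$, $\Pi_3$ and $\R_+\times\Pi_2$, where $\Pi_m=\{y>|u|^2\}\subset\R^{m-1}\times\R$ (see \cite{vinberg,jo}).

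Take $X=(y-|u|^2)\partial_y$ on the factor $\Pi_m$. The function $\chi_{\Pi_m}$ is proportional to $(y-|u|^2)^{-(m+1)/2}$, so the first term of \eqref{div} is $-(m-1)/2$. By transitivity \eqref{div} is constant, hence zero. So the polynomial $\det h$ is divisible by $(y-|u|^2)^{m-1}$, and $k\geq2(m-1)$.

This forces $k=2$ and $\Om=\Pi_2$, with $\det h$ a constant multiple of $y-u^2$. Thus $h$ identifies $\Om$ with a parabolic plane section of the cone of positive definite $2\times2$ matrices. Such a plane has an equation $\langle\xi,h\xi\rangle=1$, so $(\Om,h)$ is the model of Example \ref{sol}. For this model, $\mathrm{Sol}$ has finite index in $H(\Om,h)$.
\end{proof}

\end{document}
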